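\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Nonconvergence of large atoms]{Nonconvergence of the density and the radius of large atoms in reduced Hartree--Fock theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.}
We study the neutral ground states of the reduced Hartree--Fock model, whose potential and density satisfy
$$-\Delta\phi_Z=4\pi(Z\delta_0-\rho_Z)\quad{\rm in}\ \R^3,$$
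as the nuclear charge $Z$ tends to infinity through real values. In the Thomas--Fermi and Thomas--Fermi--von Weizs\"acker theories the density converges away from the nucleus. We show that $\rho_Z$ does not: its limit points form a nontrivial continuum of real analytic densities. It follows that the radius outside which $m$ electrons remain has different upper and lower limits, for every $m>0$ outside a discrete set. In this model and for real charges, this answers a question raised by Solovej. We also show that the maximal excess charge does not tend to zero.
\end{quote}

\section{Introduction}

The subject of this paper is the behavior, for large $Z$, of the solutions of the reduced Hartree--Fock system
\begin{equation}\label{rhf}
\begin{array}{c}
-\Delta\phi=4\pi(Z\delta_0-\rho_\gamma)\quad{\rm in}\ \R^3,\qquad \displaystyle\lim_{|x|\to\infty}\phi(x)=0,\\[3mm]
2\,\one_{(-\infty,\mu)}(-\Delta-\phi)\le\gamma\le2\,\one_{(-\infty,\mu]}(-\Delta-\phi),\qquad \Tr\gamma=Z,
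\end{array}
\end{equation}
where $Z\ge1$ is real, $\delta_0$ is the Dirac mass at the origin, $\mu\le0$ is the Fermi level, and $\gamma$ is an operator on $L^2(\R^3)$ with density $\rho_\gamma(x)=\gamma(x,x)$.

System \eqref{rhf} describes a neutral atom whose electrons, with two spin states, fill the lowest levels of their own mean field. It is the Euler--Lagrange system of
$$\cE_Z(\gamma)=\Tr\Big(-\Delta-\frac Z{|x|}\Big)\gamma+D(\rho_\gamma),\qquad D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .$$
Let $E(N,Z)$ be the infimum of $\cE_Z$ over the operators $0\le\gamma\le2$ with finite kinetic energy and $\Tr\gamma=N$. We use one known result about this problem, from \cite{S91}; see also \cite[Theorem 1]{CM}. \emph{For every real $Z>0$ the infimum $E(Z,Z)$ is attained, all minimizers have the same density $\rho_Z$, and they satisfy \eqref{rhf} with $\phi=\phi_Z:=Z|x|^{-1}-\rho_Z*|x|^{-1}$ and some $\mu=\mu_Z\le0$.} In particular $\rho_Z$ is radial. For $0<m<Z$, the radius $R_m(Z)$ of the atom is defined by
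$$\int_{|x|>R_m(Z)}\rho_Z\,dx=m .$$

The limit $Z\to\infty$ at a fixed distance from the nucleus is a problem on strong isolated singularities. In Thomas--Fermi theory the potential converges to Sommerfeld's solution, a multiple of $|x|^{-4}$; see Brezis and Lieb \cite{BL} and V\'eron \cite{V}. Solovej \cite{S90} proved that the limit also exists in Thomas--Fermi--von Weizs\"acker theory. For models with orbitals, he obtained bounds independent of $Z$ on the excess charge, the ionization energy and the radius; see \cite{S91} for \eqref{rhf} and \cite{S03} for Hartree--Fock theory. For the Schr\"odinger atom such bounds appear in the recent preprint \cite{O1}, and \cite{O2} shows that the upper and lower limits of $R_m(Z)$ have the same asymptotics as $m\to\infty$.

These results do not decide whether the two limits are equal. Solovej \cite[Section 3]{S16} suggested that they may differ, and different limits would correspond to the groups of an infinite periodic table \cite{N}. Numerical evidence for such groups is given in \cite{CSPB}. The closest rigorous result known to us is due to Bjerg and Solovej \cite{BS}. They consider the linear operators $-\Delta-\phi^{\rm TF}_{Z}$ built from the Thomas--Fermi potential, and prove that these converge in the strong resolvent sense along $Z_k\to\infty$ if and only if $D_{\rm cl}Z_k^{1/3}$ converges modulo $1$, for an explicit constant $D_{\rm cl}$. In their model the potential is prescribed and has a unique limit. As far as we know, it was open whether the density or the radius fails to converge in any self-consistent model.

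We denote by $\cL$ the set of all locally uniform limits in $\R^3\setminus\{0\}$ of sequences $\rho_{Z_k}$ with $Z_k\to\infty$. Radial functions are viewed as functions of $r=|x|$. Put
$$\tau_Z=\int_0^1\sqrt{\phi_Z(r)}\,dr,$$
and call a compact interval $J\subset[1,\infty)$ a \emph{cycle} if $\max_J\tau_Z-\min_J\tau_Z\ge2\pi$. Our main result is the following.

\begin{theorem}\label{th1}
The set $\cL$ is compact and connected, has more than one element, and consists of real analytic functions. Moreover:

$(i)$ there is a set $S\subset(0,\infty)$ with no accumulation point in $(0,\infty)$ such that
\begin{equation}\label{radii}
0<\liminf_{Z\to\infty}R_m(Z)<\limsup_{Z\to\infty}R_m(Z)<\infty\qquad\text{for all } m\in(0,\infty)\setminus S;
\end{equation}

$(ii)$ for $0<a<b$ there are $\delta>0$ and $Z_0\ge1$ such that every cycle in $[Z_0,\infty)$ contains two charges $Z,Z'$ with
$$\max_{a\le r\le b}|\rho_Z(r)-\rho_{Z'}(r)|\ge\delta .$$
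For large $Z$, the interval $[Z_0,Z]$ contains at least $cZ^{1/3}$ cycles with disjoint interiors, where $c>0$ is universal.
\end{theorem}

The regular radial solutions leave the nucleus with a phase which, modulo $\pi$, is asymptotically independent of the energy and of the angular momentum. This was found in \cite{BS} for the Thomas--Fermi potential. We verify it for $\phi_Z$, where the phase is governed by $\tau_Z$. It does not by itself imply Theorem \ref{th1}, because a limit density is a sum over infinitely many shells, and different phases could a priori produce the same sum. The main point is to exclude this, and we do it at spatial infinity. If the density were asymptotically constant over a cycle, one choice of the phase would place a full $s$-shell at the top of the occupied spectrum, while a generic choice would place no shell at that energy. The two choices give incompatible decay for the same density. No asymptotic formula for $\tau_Z$ modulo $\pi$ is needed.

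We next ask whether large atoms can bind a definite amount of extra charge. Define the electron affinity and the critical number of electrons by
$$A(Z)=E(Z,Z)-\inf_NE(N,Z),\qquad N_c(Z)=\inf\{N:\ E(N,Z)=E(Z,Z)-A(Z)\}.$$

\begin{theorem}\label{th2}
We have
$$\limsup_{Z\to\infty}A(Z)>0\qquad\text{and}\qquad\limsup_{Z\to\infty}\,(N_c(Z)-Z)>0 .$$
\end{theorem}

Thus the bound $N_c(Z)\le Z+C$ of \cite{S91} cannot be improved to $Z+o(1)$.

We stress that $Z$ is a real variable in both theorems, and that the proofs use the intermediate value theorem in $Z$. We do not prove the corresponding statements along the integers. We also do not determine the set $S$, and we do not decide whether the ionization energies converge.

Section 2 contains estimates that are uniform in $Z$, together with the compactness and analyticity of the densities. In Section 3 we analyze the phase at the nucleus and prove Theorem \ref{th1}. Theorem \ref{th2} is proved in Section 4. Two local estimates are collected in the Appendix.

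\section{Preliminary}

Throughout, $Z\ge1$, and $c,C$ denote positive constants independent of $Z$. We write $H_Z=-\Delta-\phi_Z$ and $W_Z=\phi_Z+\mu_Z$, and we drop the index $Z$ when it is fixed.

Averaging over rotations, we choose a minimizer $\gamma_Z$ that commutes with them. By Schur's lemma,
\begin{equation}\label{shells}
4\pi r^2\rho_Z(r)=\sum_{\ell\ge0}\sum_jw_{\ell,j}(r)^2,\qquad w_{\ell,j}=\big(2(2\ell+1)f_{\ell,j}\big)^{1/2}u_{\ell,j}.
\end{equation}
Here $\mu_Z\ge\lambda_{\ell,1}>\lambda_{\ell,2}>\cdots$ are the finitely many occupied eigenvalues of $H_Z$ with angular momentum $\ell$. The real function $u_{\ell,j}$ is normalized in $L^2(0,\infty)$ and solves
\begin{equation}\label{ode}
u''+\Big(\phi_Z+\lambda-\frac{\ell(\ell+1)}{r^2}\Big)u=0
\end{equation}
with $\lambda=\lambda_{\ell,j}$. It is \emph{regular}, that is, asymptotic to a nonzero multiple of $r^{\ell+1}$ at the origin. The occupation number $f_{\ell,j}$ lies in $(0,1]$, and every eigenvalue below $\mu_Z$ is occupied with $f=1$. Eigenvalues with $\ell=0$ are called $s$-levels.

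Let $P_Z(r)=r\phi_Z(r)$ and $M_Z(r)=\int_{|x|>r}\rho_Z$. Neutrality and Newton's theorem give
\begin{equation}\label{newton}
P_Z(r)=4\pi\int_r^\infty(s-r)s\rho_Z(s)\,ds .
\end{equation}
Hence $P$ is nonnegative, nonincreasing and convex, with $P(0)=Z$, $P(\infty)=0$ and $P''=4\pi r\rho$. Also
\begin{equation}\label{PM}
P(r)\le M(r)=P(r)-rP'(r)\le2P(r/2).
\end{equation}

The next three lemmas are rough versions of the Sommerfeld estimates of \cite{S91,S03}. We give direct proofs. The first is a barrier argument of the type used for the Thomas--Fermi equation in \cite{BL}.

\begin{lemma}\label{upper}
For all $r>0$,
\begin{equation}\label{up}
W_Z(r)\le C(r^{-4}+r^{-2}),\qquad\rho_Z(r)\le C(r^{-6}+r^{-3}).
\end{equation}
The sum in \eqref{shells} is finite, and $\rho_Z,\phi_Z$ are smooth on $(0,\infty)$.
\end{lemma}

\begin{proof}
The function $Y=rW=P+\mu r$ is convex and $C^1$. Let $b(r)=r^{-3}+r^{-1}+\varepsilon$ with $\varepsilon>0$, and $\Lambda=\sup Y/b$. We bound $\Lambda$ independently of $Z$ and $\varepsilon$. We may assume $\Lambda\ge800K_0$, with $K_0$ from Proposition \ref{local}. The supremum is then attained at some $s\in(0,\infty)$, where $|Y'(s)|\le3Y(s)/s$. The graph of $Y$ lies between its tangent at $s$ and the graph of $\Lambda b$. Therefore
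$$\tfrac12W(s)\le W(r)\le2W(s)\qquad\text{for }|r-s|\le s/20 .$$
Put $d=(2K_0/W(s))^{1/2}$. Since $s^2W(s)\ge\Lambda$, we have $d\le s/20$. The shell $s-d<|x|<s+d$ contains at least $c(s/d)^2$ disjoint balls of radius $d$. By Proposition \ref{local}$(ii)$,
$$Y'(s+d)-Y'(s-d)=\int_{s-d<|x|<s+d}\frac{\rho}{|x|}\,dx\ge\frac{cs}{d^2}\ge c'Y(s).$$
On the other hand, the convex function $T(r)=Y(r)-Y(s)-Y'(s)(r-s)$ satisfies $0\le T(r)\le CY(s)(r-s)^2/s^2$ for $|r-s|\le s/10$, because $\Lambda b$ touches $Y$ from above at $s$. Thus
$$Y'(s+d)-Y'(s-d)\le\frac{T(s+2d)+T(s-2d)}d\le\frac{Cd}{s^2}\,Y(s).$$
So $s^2\le Cd$, which gives $\Lambda\le s^4W(s)\le C$. Letting $\varepsilon\to0$ we obtain the first bound in \eqref{up}. The second follows from Proposition \ref{local}$(i)$ with $d=c\min(r^2,r)$.

Since also $W\le Z/r$, the function $r^2W$ is bounded above. There is no eigenvalue $\lambda\le\mu$ when $\ell(\ell+1)>\sup r^2W$, so \eqref{shells} is a finite sum. Smoothness follows by bootstrapping \eqref{ode} and \eqref{newton}.
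\end{proof}

\begin{lemma}\label{lower}
We have $|P_Z'|\le\int\rho_Z|x|^{-1}dx\le C_1Z^{4/3}$, and there is $r_0\in(0,1]$, independent of $Z$, such that
\begin{equation}\label{low}
P_Z(r)\ge c\min(Z,r^{-3})\qquad\text{for }0<r\le r_0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Tr(-\Delta-Z/|x|)\gamma_Z\le\Tr H_Z\gamma_Z\le0$. Summing hydrogenic eigenvalues gives $\Tr(-\Delta-2Z/|x|)\gamma_Z\ge-C_1Z^{7/3}$. Subtracting, we get the first assertion.

Consequently $P\ge Z/2$ on $[0,a]$, where $a=(2C_1)^{-1}Z^{-1/3}$, and $a^3P(a)\ge(16C_1^3)^{-1}$. Let $0<\beta<\min(1,(16C_1^3)^{-1})$ and $r_0\le\sqrt\beta$. Suppose that $r^3P(r)$ takes the value $\beta$ in $(a,r_0]$, and let $s$ be the first such point. Then $(r^3P)'(s)\le0$, so $|P'(s)|\ge3\beta s^{-4}$. Convexity and $P\ge0$ give $|P'(2s)|\le P(s)/s=\beta s^{-4}$.

Put $d=s^2/\sqrt\beta\le s$. For $r\ge s$ we have $W\le\phi\le d^{-2}$, so $\rho\le Cd^{-3}$ for $r\ge s+d$ by Proposition \ref{local}$(i)$. On $[s,s+d]$ we use \eqref{up}. This yields
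$$2\beta s^{-4}\le\int_s^{2s}4\pi r\rho\,dr\le C\big(\beta^{3/2}+\beta^{-1/2}r_0\big)s^{-4}.$$
This is false if we choose first $\beta$ and then $r_0$ small enough. Hence $r^3P>\beta$ on $(a,r_0]$, and \eqref{low} follows.
\end{proof}

\begin{lemma}\label{fermi}
If $W_Z\le-\kappa^2<0$ on $[R,\infty)$, with $\kappa>0$, then
\begin{equation}\label{decay}
r^2\rho_Z(r)\le R^2\rho_Z(R)\,e^{-2\kappa(r-R)}\qquad\text{for }r\ge R .
\end{equation}
Furthermore,
\begin{equation}\label{mu}
|\mu_Z|\le C,\qquad P_Z(r)\le C(1+r^{-3}),\qquad\lim_{r\to\infty}\,\sup_{Z\ge1}M_Z(r)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Each $w_{\ell,j}$ is a square integrable solution of $w''=qw$ with $q\ge\kappa^2$ on $[R,\infty)$. By the maximum principle, $|w(r)|\le|w(R)|e^{-\kappa(r-R)}$. Summing gives \eqref{decay}.

Let $\nu=|\mu_Z|$. By \eqref{up},
\begin{equation}\label{Pnu}
P(r)\le\nu r+C(r^{-3}+r^{-1}).
\end{equation}
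Suppose that $\nu$ is large. Then $P\le C\nu^{3/4}$ for $r\ge\nu^{-1/4}$, and so $W\le-\nu/4$ for $r\ge r_0/2$. From \eqref{PM}, \eqref{up} and \eqref{decay} we get $P(r_0)\le M(r_0)\le C\nu^{-1/2}$. Comparison with \eqref{low} bounds $\nu$. The bound on $P$ now follows from \eqref{Pnu} and monotonicity.

Finally let $0<\eta<1$. If $\nu\le\eta$, then \eqref{Pnu} and \eqref{PM} give $M(r)\le C\sqrt\eta$ for $r\ge2\eta^{-1/2}$. If $\nu>\eta$, then $W\le-\eta/2$ for $r\ge C/\eta$, and \eqref{decay} shows that $M(r)\to0$ at a rate depending only on $\eta$.
\end{proof}

\begin{proposition}\label{compact}
For each compact $I\subset(0,\infty)$ there is $C_I$ such that, on $I$ and for all $Z\ge1$ and $n\ge0$,
\begin{equation}\label{an}
|\rho_Z^{(n)}|+|\phi_Z^{(n)}|\le C_I^{n+1}n!\,,\qquad\sum_{\ell,j}\big(\ell(\ell+1)+|\lambda_{\ell,j}|\big)w_{\ell,j}^2\le C_I .
\end{equation}
Hence $\{\rho_Z\}$ is precompact in $C^\infty_{\rm loc}(0,\infty)$. If $Z_k\to\infty$ and $\rho_{Z_k}\to\rho$, then $\phi_{Z_k}\to\phi$ and $M_{Z_k}\to M_\rho:=\int_{|x|>r}\rho$ in $C^\infty_{\rm loc}(0,\infty)$. The functions $\rho,\phi,M_\rho$ are real analytic, $\phi$ is positive and nonincreasing, and $M_\rho$ is a decreasing bijection of $(0,\infty)$.
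\end{proposition}

\begin{proof}
Let $F(x,t)$ be the finite vector with components
$$\sqrt{2f_{\ell,j}}\ \frac{u_{\ell,j}(|x|)}{|x|}\,Y_{\ell}^{p}\Big(\frac x{|x|}\Big)\,e^{it\sqrt{\mu-\lambda_{\ell,j}}},\qquad|p|\le\ell,$$
where $Y_\ell^p$ are the spherical harmonics. Then $|F(x,t)|^2=\rho(x)$, and
$$\Delta_{x,t}F=-WF,\qquad\Delta_{x,t}W=4\pi|F|^2\qquad\text{for }x\ne0 .$$
By \eqref{up} and \eqref{mu}, $(F,W)$ is locally bounded, uniformly in $Z$. Proposition \ref{analytic} and Leibniz's rule give the first bound in \eqref{an}. The second follows from the bounds on $|\nabla F|$ and $\mu$, since the addition theorem gives
$$\sum_{\ell,j}\Big(\frac{\ell(\ell+1)}{r^2}+\mu-\lambda_{\ell,j}\Big)w_{\ell,j}^2\le4\pi r^2|\nabla_{x,t}F|^2 .$$
The convergence of $\phi_{Z_k}$ and $M_{Z_k}$ follows from \eqref{newton} and \eqref{mu}, and the limits are analytic by \eqref{an}. They are nonnegative and nonincreasing, vanish at infinity, and blow up at the origin by \eqref{low}. Being analytic, they are strictly decreasing.
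\end{proof}

\begin{lemma}\label{cont}
The map $Z\mapsto P_Z$ is continuous for the uniform norm on $[0,\infty)$. Consequently $\rho_Z$ and $\phi_Z$ depend continuously on $Z$ in $C^\infty_{\rm loc}(0,\infty)$, and $\tau_Z$ is continuous. Moreover $cZ^{1/3}\le\tau_Z\le CZ^{1/3}$.
\end{lemma}

\begin{proof}
For $0\le\gamma\le2$ with finite trace and kinetic energy, \eqref{rhf} gives
\begin{equation}\label{convex}
\begin{split}
\cE_Z(\gamma)-\cE_Z(\gamma_Z)&=\Tr H_Z(\gamma-\gamma_Z)+D(\rho_\gamma-\rho_Z)\\
&\ge\mu_Z(\Tr\gamma-Z)+D(\rho_\gamma-\rho_Z).
\end{split}
\end{equation}
Take $\gamma=\gamma_{Z'}$, and add the same inequality with $Z$ and $Z'$ exchanged. By Lemmas \ref{lower} and \ref{fermi},
$$D(\rho_Z-\rho_{Z'})\le C(Z+Z')^{4/3}|Z-Z'| .$$
The radial function $U=(\rho_Z-\rho_{Z'})*|x|^{-1}$ satisfies $rU(r)^2\le\int_0^\infty s^2U'(s)^2ds=2D(\rho_Z-\rho_{Z'})$. Thus $P_{Z'}\to P_Z$ uniformly on bounded intervals as $Z'\to Z$, and on $[0,\infty)$ by \eqref{PM} and \eqref{mu}. The remaining continuity statements follow from \eqref{an} and dominated convergence. The bounds on $\tau_Z$ follow from \eqref{low} and from $P_Z\le\min(Z,Cr^{-3})$ on $(0,1]$.
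\end{proof}

\section{Oscillation of the density}

In this section we prove Theorem \ref{th1}. For a nontrivial real solution $u$ of \eqref{ode} and $r\le r_0$, put
$$\zeta_Z[u]=\phi_Z^{-1/2}(\phi_Z^{1/4}u)'+i\,\phi_Z^{1/4}u .$$
This function does not vanish. Two such solutions of the same equation are proportional if and only if the arguments of $\zeta_Z$ agree modulo $\pi$ at one point. We write $\zeta[u]$ when $\phi_Z$ is replaced by a limit potential $\phi$. The following lemma is the counterpart for $\phi_Z$ of the WKB analysis in \cite{BS}.

\begin{lemma}\label{phase}
Fix $\ell\ge0$ and $K>0$. There is $C_{\ell,K}$ with the following properties.

$(i)$ Given $r\in(0,r_0]$, for all sufficiently large $Z$, every real regular solution $u$ of \eqref{ode} with $\lambda\in[-K,0]$ satisfies
\begin{equation}\label{ph}
\dist\Big(\arg\zeta_Z[u](r)+\int_r^1\sqrt{\phi_Z}\,ds+\frac\pi4-\tau_Z,\ \pi\Z\Big)\le C_{\ell,K}\,r .
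\end{equation}

$(ii)$ For all sufficiently large $Z$, every such solution with $\|u\|_{L^2}=1$ satisfies $\|u\|_{L^\infty}\le C_{\ell,K}$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\ell$ and $K$. On $(0,r_0]$ the function $P$ is comparable to $\min(Z,r^{-3})$. So $r|P'|\le CP$ by \eqref{PM}, and Proposition \ref{local}$(i)$ gives
$$r^2P''=4\pi r^3\rho\le Cr^3\big(\phi(r/2)+r^{-2}\big)^{3/2}\le C(r^3P)^{1/2}P+C\le CP .$$
Hence $r|\phi'|+r^2|\phi''|\le C\phi$ there.

Make the Liouville transformation $\xi=\int_0^r\sqrt\phi$, $y=\phi^{1/4}u$. Then $\zeta_Z[u]=y_\xi+iy$ and
$$y_{\xi\xi}+(1+g)y=0,\qquad g=\phi^{-1}\big(\lambda-\ell(\ell+1)r^{-2}\big)+\phi^{-3/4}(\phi^{-1/4})'' .$$
The amplitude $\alpha=e^{-i\xi}\zeta_Z[u]$ satisfies $|\alpha_\xi|=|gy|\le|g||\alpha|$, and $|g|\le C/(r^2\phi)$. For $1/Z\le T/Z\le r\le r_0$ we obtain from \eqref{low}
\begin{equation}\label{amp}
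\Big|\log\frac{\alpha(r)}{\alpha(T/Z)}\Big|\le C\int_{T/Z}^r\frac{ds}{s^2\sqrt\phi}\le C\int_{T/Z}^r\big(Z^{-1/2}s^{-3/2}+1\big)ds\le C(T^{-1/2}+r).
\end{equation}

Near the nucleus use the variable $x=Zr$. By Lemma \ref{lower}, $P(x/Z)/Z\to1$ in $C^1[0,T]$ for fixed $T$. The Volterra equation for the regular solution then shows that a multiple of $u(x/Z)$ converges in $C^1[0,T]$, uniformly in $\lambda$, to $\sqrt x\,J_{2\ell+1}(2\sqrt x)$. This is the regular solution for the potential $1/x$ at energy zero. For it $\xi=2\sqrt x$, and $y$ is a multiple of
$$\sqrt{\pi\xi/2}\,J_{2\ell+1}(\xi)=(-1)^\ell\sin(\xi-\pi/4)+O(\xi^{-1}),$$
with the corresponding expansion for the derivative. Therefore
$$\dist\big(\arg\alpha(T/Z)+\pi/4,\ \pi\Z\big)\le CT^{-1/2}$$
for large $Z$. Taking $T=r^{-2}$ and using \eqref{amp}, we get \eqref{ph}.

For $(ii)$, the coefficients of \eqref{ode} are uniformly bounded on $[r_0/2,\infty)$, so $|u|+|u'|\le C$ on $[r_0,\infty)$. By \eqref{amp} with $T=1$, $|\alpha|\le C$ on $[1/Z,r_0]$, and there $|u|\le\phi^{-1/4}|\alpha|\le C$. On $(0,1/Z]$ the convergence to the Bessel solution gives $|u|\le CZ^{-1/2}|\alpha(1/Z)|$.
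\end{proof}

An occupied $s$-shell with bounded energy survives in the limit, and its energy stays away from zero.

\begin{lemma}\label{sshell}
Let $Z_k\to\infty$ and $\rho_{Z_k}\to\rho$. Suppose that $H_{Z_k}$ has an $s$-level $\lambda_k$ with occupation number at least $1/2$, and that $\lambda_k\to\lambda_*>-\infty$. Then $\lambda_*<0$, and there is a function $v$ with
\begin{equation}\label{v}
v''+(\phi+\lambda_*)v=0,\qquad\int_0^\infty v^2dr=1,\qquad v^2\le4\pi r^2\rho .
\end{equation}
\end{lemma}

\begin{proof}
The normalized eigenfunctions satisfy $u_k^2\le4\pi r^2\rho_{Z_k}$, and a subsequence converges in $C^1_{\rm loc}(0,\infty)$ to a solution $v$. No mass is lost at the origin, by Lemma \ref{phase}$(ii)$, or at infinity, by \eqref{mu}. This proves \eqref{v}.

Suppose that $\lambda_*=0$. Since $\phi>0$, the function $|v|$ is concave wherever $v\ne0$. If $v$ has no large zeros, then $|v|$ is eventually nondecreasing, which contradicts $v\in L^2$. Otherwise $v$ has infinitely many zeros in $(1,\infty)$, at mutual distances at least $\pi\phi(1)^{-1/2}$. Sonin's function $v^2+v'^2/\phi$ is nondecreasing, because $\phi'\le0$. So the successive maxima of $|v|$ do not decrease, and concavity again gives $v\notin L^2$.
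\end{proof}

We now pass to the limit in \eqref{shells}.

\begin{proposition}\label{limit}
Let $Z_k\to\infty$, $\rho_{Z_k}\to\rho$ and $\tau_{Z_k}\to\tau$ modulo $\pi$. Then
\begin{equation}\label{sum}
4\pi r^2\rho(r)=\sum_nw_n(r)^2\qquad\text{for all }r>0,
\end{equation}
where the sum is at most countable and each $w_n$ is a nontrivial real solution of
\begin{equation}\label{odel}
w''+\Big(\phi+\lambda-\frac{\ell(\ell+1)}{r^2}\Big)w=0
\end{equation}
for some $\ell=\ell_n\ge0$ and $\lambda=\lambda_n\le0$, satisfying
\begin{equation}\label{bc}
\lim_{r\to0}\Big(\arg\zeta[w](r)+\int_r^1\sqrt\phi\,ds+\frac\pi4\Big)=\tau\quad\text{in }\R/\pi\Z .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\ell$ and $K$. By Lemma \ref{phase}$(ii)$ there is $\varepsilon>0$ such that, for large $k$, every $u_{\ell,j}$ with $\lambda_{\ell,j}\ge-K$ has at least half of its mass in $(\varepsilon,\infty)$. All these shells, except possibly the first, are full. Their number is therefore at most $1+M_{Z_k}(\varepsilon)$, which is bounded in $k$.

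After extracting a diagonal subsequence, we may divide the pairs $(\ell,j)$ into two classes. For a pair in the first class, the shell exists for large $k$, the energy $\lambda_{\ell,j}$ has a finite limit, and $w_{\ell,j}$ converges in $C^1_{\rm loc}(0,\infty)$ to a solution of \eqref{odel}. For a pair in the second class, either the shell is absent for large $k$ or $\lambda_{\ell,j}\to-\infty$.

Given $K$, for large $k$ all shells with $\ell\le K$ and $\lambda_{\ell,j}\ge-K$ belong to a fixed finite subset of the first class. By \eqref{an}, the other shells contribute at most $C_I/K$ to \eqref{shells} on a compact set $I$. Letting $k\to\infty$ and then $K\to\infty$, we obtain \eqref{sum}, where the $w_n$ are the nonzero limits. For each of them \eqref{ph} passes to the limit and gives \eqref{bc}.
\end{proof}

The next proposition is the central step.

\begin{proposition}\label{rigid}
There is no sequence of cycles $J_k$ with $\min J_k\to\infty$ such that $\rho_Z$ converges in $C_{\rm loc}(0,\infty)$ to a single density $\rho$ as $k\to\infty$, uniformly for $Z\in J_k$.
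\end{proposition}

\begin{proof}
Suppose that such a sequence exists. By Proposition \ref{compact}, $\phi_Z\to\phi$ in $C^\infty_{\rm loc}(0,\infty)$, uniformly for $Z\in J_k$. By \eqref{mu} we may assume that
$$\lambda_*=\lim_{k\to\infty}\,\inf_{Z\in J_k}\mu_Z$$
exists and belongs to $(-\infty,0]$.

\smallskip
{\it Step 1: given $\lambda<0$, for all large $k$ there is $Z\in J_k$ for which $\lambda$ is an $s$-level.}
Choose $R$ such that $\phi_Z+\lambda\le\lambda/2$ on $[R,\infty)$ for all $Z\ge1$. Consider \eqref{ode} with $\ell=0$. Let $u_Z$ be the regular solution with $u_Z'(0)=1$, and let $v_Z$ be the solution that is square integrable at infinity with $v_Z(R)=1$. On $(R,\infty)$ the function $v_Z$ solves a uniformly coercive Dirichlet problem. It follows that $v_Z$ converges in $C^1_{\rm loc}(0,\infty)$, uniformly for $Z\in J_k$, to a nontrivial limit. By Lemma \ref{cont}, both $u_Z$ and $v_Z$ are continuous in $Z$.

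Fix $r$ so small that the right side of \eqref{ph} is less than $1/2$, and choose the arguments of $\zeta_Z[u_Z](r)$ and $\zeta_Z[v_Z](r)$ continuously on $J_k$. For large $k$, the multiple of $\pi$ that realizes the distance in \eqref{ph} is then constant on $J_k$. Since $J_k$ is a cycle, the oscillation on $J_k$ of
$$\arg\zeta_Z[u_Z](r)-\arg\zeta_Z[v_Z](r)$$
is at least $2\pi-1-o(1)>\pi$. So this difference belongs to $\pi\Z$ for some $Z\in J_k$. For that $Z$ the two solutions are proportional, and $\lambda$ is an eigenvalue.

\smallskip
{\it Step 2: a lower bound for $\rho$.}
If $\lambda<\lambda_*$, the level found in Step 1 lies below $\mu_Z$ for large $k$, so it is full. Letting $\lambda\uparrow\lambda_*$ along a diagonal sequence and applying Lemma \ref{sshell}, we find that $\lambda_*<0$ and that there is $v$ satisfying \eqref{v}.

\smallskip
{\it Step 3: an upper bound for $\rho$.}
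Choose charges in $J_k$ whose Fermi levels tend to $\lambda_*$. Since $\phi_Z\le C/r$ for $r\ge1$, passing to the limit in \eqref{decay} gives
\begin{equation}\label{rate}
r^2\rho(r)=O(e^{-2\kappa r})\quad\text{as }r\to\infty,\qquad\text{for every }0<\kappa<|\lambda_*|^{1/2}.
\end{equation}

\smallskip
{\it Step 4: choice of a generic phase.}
For each $\ell$, the solutions of \eqref{odel} with $\lambda=\lambda_*$ that are square integrable at infinity form a line. Its nonzero elements satisfy \eqref{bc} for at most one $\tau\in\R/\pi\Z$. Choose $\tau$ different from these countably many values. As $J_k$ is a cycle, there is $Z_k\in J_k$ with $\tau_{Z_k}=\tau$ modulo $\pi$. Apply Proposition \ref{limit} to this sequence. Each $w_n$ in \eqref{sum} is square integrable at infinity, so $\lambda_n\ne\lambda_*$ by the choice of $\tau$.

We claim that $\lambda_n<\lambda_*$. Otherwise choose $|\lambda_n|^{1/2}<\kappa'<\kappa<|\lambda_*|^{1/2}$. For large $r$ we have $w_n''=qw_n$ with $|q|\le\kappa'^2$. The positive function $G=w_n'^2+\kappa'^2w_n^2$ then satisfies $|G'|\le2\kappa'G$, so $G\ge ce^{-2\kappa'r}$. But \eqref{rate} shows that $w_n$, and hence $w_n''$ and $w_n'$, are $O(e^{-\kappa r})$. This contradiction proves the claim.

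\smallskip
{\it Step 5: conclusion.}
Choose $R$ with $\phi+\lambda_*<0$ on $[R,\infty)$. There $v$ and all the $w_n$ have no zeros, and we may take them positive. The Wronskian $w_n'v-w_nv'$ vanishes at infinity and has derivative
$$\big(\lambda_*-\lambda_n+\ell_n(\ell_n+1)r^{-2}\big)w_nv>0 .$$
So $w_n/v$ decreases on $[R,\infty)$. It tends to zero, because $w_n'/w_n\to-|\lambda_n|^{1/2}$ and $v'/v\to-|\lambda_*|^{1/2}$. The series $\sum_n(w_n/v)^2$ converges at $R$, so dominated convergence gives
$$\frac{4\pi r^2\rho(r)}{v(r)^2}=\sum_n\Big(\frac{w_n(r)}{v(r)}\Big)^2\longrightarrow0\qquad\text{as }r\to\infty .$$
By \eqref{v} the left side is at least $1$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th1}.}
We begin with $(ii)$. The number of cycles is given by Lemma \ref{cont}. If $\delta$ and $Z_0$ did not exist, there would be cycles $J_k\subset[k,\infty)$ on which any two densities differ by less than $1/k$ on $[a,b]$. Passing to a subsequence, we may assume $\rho_{Z_k}\to\rho$ for some $Z_k\in J_k$. For any other choice $Z_k'\in J_k$, every limit point of $\rho_{Z_k'}$ equals $\rho$ on $[a,b]$, and hence everywhere by analyticity. By compactness the convergence to $\rho$ is uniform for $Z\in J_k$. This contradicts Proposition \ref{rigid}.

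The set $\cL$ is the limit set of a continuous precompact path in a metric space, so it is nonempty, compact and connected. Its elements are analytic by Proposition \ref{compact}, and by $(ii)$ it contains two different elements $\rho$ and $\tilde\rho$.

If $\rho_{Z_k}\to\sigma\in\cL$, then $R_m(Z_k)\to M_\sigma^{-1}(m)\in(0,\infty)$ by Proposition \ref{compact}. This gives the two outer inequalities in \eqref{radii}. The analytic function $M_\rho-M_{\tilde\rho}$ is not identically zero, so its zero set has no accumulation point in $(0,\infty)$. Let $S$ be the image of this zero set under the homeomorphism $M_\rho$. For $m\notin S$, the numbers $M_\rho^{-1}(m)$ and $M_{\tilde\rho}^{-1}(m)$ are different limit points of $R_m(Z)$. This proves $(i)$.
\hfill$\Box$

\section{Existence of negative ions}

To bind extra charge we place it in an $s$-shell that has negative energy and is not full. Such shells are provided by the next proposition.

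\begin{proposition}\label{vacancy}
There is $\eta\in(0,1)$ such that, for an unbounded set of charges $Z$, the number $-\eta$ is an $s$-level of $H_Z$ which is empty or has occupation number less than $1/2$.
\end{proposition}

\begin{proof}
By Proposition \ref{compact} and Lemma \ref{sshell}, there are $\eta\in(0,1)$ and $Z_1$ such that, for $Z\ge Z_1$, no $s$-level in $[-\eta,0]$ has occupation number at least $1/2$.

Let $e_n(Z)$ be the $n$-th min-max value of $-d^2/dr^2-P_Z/r$ on $(0,\infty)$, with the Dirichlet condition at $0$. It is continuous in $Z$ by Lemma \ref{cont}, since $1/r$ is infinitesimally form bounded. Given $Z_2\ge Z_1$, choose $n$ so large that
$$e_n(Z_2)\ge-\frac{Z_2^2}{4n^2}>-\eta .$$
Take $n$ disjoint dyadic intervals close to the origin, and a rescaled bump function on each. By \eqref{low}, $\phi_Z\ge cr^{-4}$ on all of these intervals when $Z$ is large. If the intervals are small enough, these test functions give $e_n(Z)<-1$ for large $Z$. Hence $e_n(Z)=-\eta$ for some $Z>Z_2$.
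\end{proof}

\noindent{\bf Proof of Theorem \ref{th2}.}
Let $Z$ be one of the charges in Proposition \ref{vacancy}. Let $u$ be the corresponding normalized radial eigenfunction, and $\psi=u(|x|)/(\sqrt{4\pi}|x|)$. For large $Z$, Lemma \ref{phase}$(ii)$ gives
$$D(\psi^2)=\int_0^\infty\frac{u(r)^2}r\int_0^ru(s)^2ds\,dr\le\|u\|_{L^\infty}^2\le C_2,$$
with $C_2\ge1$ independent of $Z$. For $0\le t\le1$ the operator $\gamma=\gamma_Z+t|\psi\rangle\langle\psi|$ satisfies $0\le\gamma\le2$. By the identity in \eqref{convex},
$$\cE_Z(\gamma)\le E(Z,Z)-\eta t+C_2t^2 .$$
Taking $t=\eta/(2C_2)$, we get $A(Z)\ge\eta^2/(4C_2)$.

The inequality in \eqref{convex} gives $E(N,Z)\ge E(Z,Z)+\mu_Z(N-Z)$ for every $N$. If $E(N,Z)=E(Z,Z)-A(Z)$, then $|\mu_Z|(N-Z)\ge A(Z)$. Since $|\mu_Z|\le C$, it follows that $N_c(Z)-Z\ge\eta^2/(4CC_2)$.
\hfill$\Box$

\begin{remark}
The nonconvergence of $\rho_Z$ would extend to integer charges if one knew that $Z\mapsto\rho_Z$ cannot run through a nontrivial loop, away from the nucleus, within a unit interval of large charges. Lemma \ref{cont} is not uniform in $Z$ and does not give this. We leave the question open.
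\end{remark}

\section{Appendix}

We first prove the local bounds on the density. The device of adding a variable in part $(i)$ is standard for sums of eigenfunctions; see \cite{JL}.

\begin{proposition}\label{local}
There are universal constants $C$ and $K_0$ such that the following holds for every open ball $B=B_d(x)\subset\R^3$.

$(i)$ If $W_Z\le d^{-2}$ in $B$, then $\rho_Z(x)\le Cd^{-3}$.

$(ii)$ If $\omega\le W_Z\le4\omega$ in $B$ and $d^2\omega\ge K_0$, then $\int_B\rho_Z\ge2/81$.
\end{proposition}

\begin{proof}
$(i)$ Let $\psi_1,\dots,\psi_n$ be orthonormal eigenfunctions of $H_Z$ with eigenvalues $\lambda_j\le\mu_Z$, and let $\sum|c_j|^2=1$. The function
$$F(y,t)=\sum_jc_j\psi_j(y)\cos\big(t\sqrt{\mu_Z-\lambda_j}\big)$$
satisfies $\Delta_{y,t}F=-W_ZF$ and $\|F(\cdot,t)\|_{L^2}\le1$. Hence $|F(y,t)|^2\cosh(\sqrt2\,s/d)$ is subharmonic in $(y,t,s)\in B\times\R^2$. The mean value inequality on the ball of radius $d$ centered at $(x,0,0)$ gives $|F(x,0)|^2\le Cd^{-3}$. Optimizing over $(c_j)$, we obtain $\sum_j|\psi_j(x)|^2\le Cd^{-3}$. The claim follows from \eqref{rhf}.

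$(ii)$ Fix $\chi\in C_c^\infty(B_1(0))$ with $\|\chi\|_{L^2}=1$, and put $K_0=2\|\Delta\chi\|_{L^2}$. Let $h(y)=d^{-3/2}\chi((y-x)/d)$, $L=-\Delta-W_Z$ and $\Pi=\one_{(-\infty,0)}(L)$. Then $\|\Delta h\|\le\omega/2$, so $\langle h,Lh\rangle\le-\omega/2$ and $\|Lh\|\le9\omega/2$. Since
$$\langle h,Lh\rangle\ge\langle\Pi h,Lh\rangle\ge-\|\Pi h\|\,\|Lh\|,$$
we have $\|\Pi h\|\ge1/9$. Finally $\gamma_Z\ge2\Pi$, and so $\int_B\rho_Z\ge\langle h,\gamma_Zh\rangle\ge2/81$.
\end{proof}

The analyticity of solutions of analytic elliptic systems is classical \cite{M}. We include the short proof for quadratic systems, because we need constants that do not depend on the number of unknowns.

\begin{proposition}\label{analytic}
Let $X$ be a Euclidean space and $Q:X\times X\to X$ a bilinear map with $|Q(a,b)|\le q|a||b|$. Let $B\subset\R^4$ be a ball of radius at most $1$, and $d(y)=\dist(y,\partial B)$. If $U\in C^\infty(\overline B;X)$ satisfies $\Delta U=Q(U,U)$ and $|U|\le A_0$, then
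$$N_n:=\max_{|\beta|=n}\,\sup_B\,d^n|\partial^\beta U|\le A_0L^nn!\qquad\text{for all }n\ge0,$$
where $L$ depends only on $qA_0$.
\end{proposition}

\begin{proof}
The interior gradient estimate
$$|\partial_iV(y)|\le C\Big(\delta^{-1}\sup_{B_\delta(y)}|V|+\delta\sup_{B_\delta(y)}|\Delta V|\Big)$$
holds for $X$-valued functions with the scalar constant, as one sees by pairing with unit vectors. Apply it to $V=\partial^\beta U$, $|\beta|=n$, with $\delta=d(y)/(n+1)$. For $y'\in B_\delta(y)$ we have $d(y)^n\le e\,d(y')^n$. Leibniz's rule therefore gives
$$N_{n+1}\le Ce\Big((n+1)N_n+\frac q{n+1}\sum_{j=0}^n\binom njN_jN_{n-j}\Big).$$
If $N_j\le A_0L^jj!$ for $j\le n$, the right side is at most $Ce(1+qA_0)A_0L^n(n+1)!$. The induction closes with $L=Ce(1+qA_0)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} A. Bjerg and J. P. Solovej, Periodicity of atomic structure in a Thomas--Fermi mean-field model, arXiv:2406.19839.

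\bibitem{BL} H. Brezis and E. H. Lieb, Long range atomic potentials in Thomas--Fermi theory, {\it Comm. Math. Phys.} 65 (1979), 231--246.

\bibitem{CM} E. Canc\`es and N. Mourad, A numerical study of the extended Kohn--Sham ground states of atoms, arXiv:1702.01004.

\bibitem{CSPB} L. A. Constantin, J. C. Snyder, J. P. Perdew and K. Burke, Ionization potentials in the limit of large atomic number, {\it J. Chem. Phys.} 133 (2010), 241103.

\bibitem{JL} D. Jerison and G. Lebeau, Nodal sets of sums of eigenfunctions, in {\it Harmonic Analysis and Partial Differential Equations}, Univ. Chicago Press, 1999, 223--239.

\bibitem{M} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, {\it Amer. J. Math.} 80 (1958), 198--218.

\bibitem{N} P. T. Nam, The ionization problem in quantum mechanics, arXiv:2206.15393.

\bibitem{O1} OpenAI, Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms, preprint, September 2026, github.com/openai/math.

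\bibitem{O2} OpenAI, Generalized outer-electron radii of neutral Coulomb atoms, preprint, September 2026, github.com/openai/math.

\bibitem{S90} J. P. Solovej, Universality in the Thomas--Fermi--von Weizs\"acker model of atoms and molecules, {\it Comm. Math. Phys.} 129 (1990), 561--598.

\bibitem{S91} J. P. Solovej, Proof of the ionization conjecture in a reduced Hartree--Fock model, {\it Invent. Math.} 104 (1991), 291--311.

\bibitem{S03} J. P. Solovej, The ionization conjecture in Hartree--Fock theory, {\it Ann. of Math.} 158 (2003), 509--576.

\bibitem{S16} J. P. Solovej, A new look at Thomas--Fermi theory, {\it Molecular Physics} 114 (2016), 1036--1040; arXiv:1601.00497.

\bibitem{V} L. V\'eron, Singular solutions of some nonlinear elliptic equations, {\it Nonlinear Anal.} 5 (1981), 225--242.

\end{thebibliography}
\end{document}
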